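\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newtheorem*{Main}{Theorem 1}
\newtheorem*{CorManifolds}{Corollary 2}
\newtheorem*{CorRational}{Corollary 3}
\newtheorem*{survival}{Lemma 2.1}
\newtheorem*{polymer}{Proposition 3.1}
\newtheorem*{criterion}{Proposition 5.1 (the embedding criterion)}
\newtheorem*{unitary}{Proposition 5.2 (the unitary subgroup)}
\newtheorem*{recurrence}{Lemma 5.3}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title{Right-Angled Artin Groups and Hyperbolic Manifold Groups in $p$-adic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a given right-angled Artin group embeds, without distortion, in every lattice of every simple group of type $B$, $C$ or $D$ and of sufficiently large rank over a local field of characteristic zero. In type $A$ this is false, but it holds when the rank is large compared with the degree of the division algebra that defines the lattice. It follows that cocompact lattices in $p$-adic groups contain fundamental groups of closed hyperbolic manifolds of every dimension, and that every virtually special group is a group of rational orthogonal matrices.
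\end{abstract}

\section{Introduction}

Let $K$ be a local field of characteristic zero, let $\bG$ be a connected, absolutely almost simple algebraic group over $K$, and let $\Lambda$ be a lattice in $\bG(K)$. We are interested in the finitely generated groups that occur as subgroups of $\Lambda$.

When $K$ is a $p$-adic field, $\Lambda$ acts properly and cocompactly on a locally finite Euclidean building, and the known supply of subgroups is small. A basic test is whether $\Lambda$ can contain the fundamental group of a closed hyperbolic manifold of a given dimension. The usual tools of the real case are not available here. There are no convex cones on which to play ping-pong. There are also no Anosov representations of one-ended groups, because such a group has connected boundary and a $p$-adic flag variety is totally disconnected.

We approach the problem through \textit{right-angled Artin groups}. Given a finite simplicial graph $\Gamma$, the group $A_\Gamma$ is generated by the vertices of $\Gamma$, subject to the relations that adjacent vertices commute. A group is \textit{virtually compact special} if it has a finite index subgroup that is the fundamental group of a compact special cube complex. Such a group has a finite index subgroup that is quasi-isometrically embedded in some $A_\Gamma$ \cite{HW}. The class includes all hyperbolic groups that act properly and cocompactly on CAT(0) cube complexes, and in particular all closed hyperbolic $3$-manifold groups \cite{Agol}.

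Fix an embedding $\bG \subset SL_N$, and let $\|g\|$ be the largest absolute value of an entry of $g$. We call a finitely generated subgroup $H < \bG(K)$ \textit{undistorted} if there are constants $c, C>0$ with $\log\|h\| \geq c|h| - C$ for all $h \in H$, where $|h|$ is word length. This says that the orbit map of $H$ to the building or symmetric space is a quasi-isometric embedding.

In Section 2 we attach to a graph $\Gamma$ with $k \geq 1$ vertices an integer $M(\Gamma)$ between $2$ and $2^{k^2}$. In Section 4 we recall that a higher rank lattice $\Lambda$ in a classical group is defined by a division algebra over a number field. We write $d(\Lambda)$ for the degree of this algebra. Our main result is the following.

\begin{Main}
Let $\Gamma$ be a finite graph, let $K$ be a local field of characteristic zero, let $\bG$ be a connected, absolutely almost simple $K$-group, and let $\Lambda$ be any lattice in $\bG(K)$. Suppose that one of the following holds.
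\begin{enumerate}
\item $\bG$ is not of type $A$, and $\rank_K \bG \geq 16\, M(\Gamma)$.
\item $\bG$ is of type $A$, and $\rank_K \bG \geq 8\, d(\Lambda)\, M(\Gamma)$.
\end{enumerate}
Then $\Lambda$ contains an undistorted subgroup isomorphic to $A_\Gamma$.
\end{Main}

The bound in the first case depends neither on the field nor on the lattice. No such bound exists in type $A$: there are lattices of arbitrarily large rank that do not contain $F_2 \times \mathbb{Z}$ (see the example in Section 4).

\begin{CorManifolds}
Let $H$ be a virtually compact special group. There is a number $r(H)$ such that if $\bG$ is not of type $A$ and $\rank_K \bG \geq r(H)$, then every lattice in $\bG(K)$ contains an undistorted copy of a finite index subgroup of $H$. In particular, for each $n \geq 2$, all such lattices of sufficiently large rank contain undistorted fundamental groups of closed hyperbolic $n$-manifolds.
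\end{CorManifolds}

\begin{CorRational}
Let $H$ be a group with a finite index subgroup that embeds in some $A_\Gamma$. There is an integer $N$ such that, for every prime $p$, the group $H$ embeds in $SO_N(\mathbb{Z}[1/p])$, the group of rotation matrices with entries in $\mathbb{Z}[1/p]$. In particular, every closed hyperbolic $3$-manifold group embeds in some $SO_N(\mathbb{Q})$, and in a cocompact lattice of $SO_N(\mathbb{Q}_p)$.
\end{CorRational}

Over archimedean fields, surface subgroups of cocompact lattices were constructed by Kahn and Markovic \cite{KM}, by Hamenst\"adt \cite{Ham}, and by Kahn, Labourie and Mozes \cite{KLM}. Right-angled Artin groups are linear over $\mathbb{Z}$ (see \cite{DJ}), and Douba \cite{Douba}, using an argument of Agol, embedded irreducible right-angled Coxeter groups in suitably chosen cocompact lattices of real orthogonal groups. Over non-archimedean fields, the closest results we know of concern free products. Douba, Kubrak and Tsouvalas \cite{DKT} found an undistorted $\mathbb{Z}^2 * \mathbb{Z}$ in every lattice of $SL_3(K)$. Tsouvalas \cite{Tsou} showed that the class of discrete linear groups over such fields is closed under free products, and constructed quasi-isometric embeddings of doubles of free groups over discretely valued fields that need not be locally compact. A related question of Fisher, Larsen, Spatzier and Stover \cite{FLSS} asks for proper actions of surface groups on products of locally finite trees; see also \cite{Button}. Our theorem does not address that question, or lattices of small rank. It also leaves open which hyperbolic groups embed in type $A$ lattices with $d(\Lambda)$ comparable to the rank.

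In Section 2 we encode the words of $A_\Gamma$ by rank one operators acting on the factors of a tensor product. Section 3 contains an estimate that will control the effect of perturbing these operators. In Section 4 we collect the facts about arithmetic lattices that we need. Theorem 1 and its corollaries are proved in Section 5.

\section{The registers of a graph}

\paragraph{Words.} Let $\Gamma$ be a finite simplicial graph with $k \geq 1$ vertices. A \textit{letter} is a symbol $x = a^{\pm 1}$, where $a$ is a vertex of $\Gamma$. We call $a$ the \textit{vertex of} $x$. Since words will act as operators, we write them as $x_n \cdots x_1$ and read them from the right, and we denote the vertex of $x_i$ by $a_i$. A word is \textit{geodesic} if no shorter word represents the same element of $A_\Gamma$. In a geodesic word it cannot happen that $x_i = x_j^{-1}$ with $j<i$ while $a_{j+1}, \ldots, a_{i-1}$ are all adjacent to $a_i$, since these two letters could then be deleted.

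\paragraph{Definition} A \textit{system of registers} for $\Gamma$ is a collection $\cR$ of nonempty sets of vertices with the following properties.
\begin{enumerate}
\item No member of $\cR$ contains two adjacent vertices.
\item Every vertex, and every pair of distinct non-adjacent vertices, is contained in a member of $\cR$.
\end{enumerate}
We let $M(\Gamma)$ be the least value of $\prod_{e \in \cR} 2|e|$ over all systems of registers.

\bigskip

One system consists of the pairs of distinct non-adjacent vertices, together with a singleton for each vertex that lies in no such pair. This shows that $2 \leq M(\Gamma) \leq 2^{k^2}$. From now on we fix a system $\cR$ attaining the minimum, and write $M = M(\Gamma)$.

A \textit{state} is a function $\sigma$ that assigns to each $e \in \cR$ a letter whose vertex lies in $e$. The set $\Sigma$ of states has $M$ elements. A \textit{local state at} $a$ is a function of the same kind, defined only on the registers that contain $a$. We denote the set of local states at $a$ by $\Sigma_a$. For $x = a^{\pm 1}$ we let $[x] \in \Sigma_a$ be the constant function with value $x$. One should think of a register as remembering the last letter that was written to it. This is a form of the asynchronous automata used in the theory of partially commutative monoids \cite{Zielonka}.

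\paragraph{Local operators.} Let $V$ be the $K$-vector space with basis $\Sigma$, and let $V_a$ be the one with basis $\Sigma_a$. The space $V$ is a tensor product with one factor for each register, and $V_a$ is the product of the factors whose registers contain $a$. An operator on $V_a$ therefore acts on $V$, by the identity on the remaining factors.

Adjacent vertices share no register. Hence \textit{every} choice of elements $g_a \in GL(V_a)$ defines a homomorphism $A_\Gamma \to GL(V)$. Representations of this shape appear as random matrix models in the work of Charlesworth and Collins \cite{CC}.

For a letter $x$ with vertex $a$, define an operator $P_x$ on $V_a$ by
$$P_x \xi = \begin{cases} 0 & \text{if } \xi = [x^{-1}], \\ [x] & \text{if } \xi \in \Sigma_a,\ \xi \neq [x^{-1}]. \end{cases}$$
Each $P_x$ is an idempotent of rank one, and $P_x P_{x^{-1}} = 0$.

\begin{survival}
Let $x_n \cdots x_1$ be a geodesic word. There is a state $\sigma_0$ such that $P_{x_n} \cdots P_{x_1} \sigma_0$ is a state, and in particular is not zero.
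\end{survival}

\paragraph{Proof.} For $e \in \cR$, let $\sigma_0(e) = x_i$, where $i$ is the least index with $a_i \in e$. If there is no such index, choose $\sigma_0(e)$ arbitrarily. Let $\sigma_i$ be obtained from $\sigma_{i-1}$ by writing $x_i$ in every register that contains $a_i$. We have $P_{x_i}\sigma_{i-1} = \sigma_i$ provided that some register $e$ containing $a_i$ has $\sigma_{i-1}(e) \neq x_i^{-1}$. So it is enough to find such a register for each $i$.

Suppose first that $a_1, \ldots, a_{i-1}$ are all adjacent to $a_i$. Then none of them lies in a register containing $a_i$, and every such register has $\sigma_{i-1}(e) = \sigma_0(e) = x_i$.

Otherwise, let $j<i$ be the largest index such that $a_j$ is not adjacent to $a_i$, where we allow $a_j = a_i$. Choose a register $e$ that contains both $a_i$ and $a_j$. The vertices $a_{j+1}, \ldots, a_{i-1}$ are adjacent to $a_i$, so they do not lie in $e$, and $\sigma_{i-1}(e) = x_j$. Since the word is geodesic, $x_j \neq x_i^{-1}$. $\Box$

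\paragraph{Example.} Let $\Gamma$ have vertices $a,b,c$ and a single edge joining $a$ to $b$, so that $A_\Gamma = \mathbb{Z}^2 * \mathbb{Z}$. Take the registers $\{a,c\}$ and $\{b,c\}$. Then $V = K^4 \otimes K^4$. The generator $a$ acts on the first factor, $b$ acts on the second, and $c$ acts on both. We have $P_{a^{-1}} P_b P_a = 0$, because $b$ leaves the letter $a$ in the first register. On the other hand $P_{a^{-1}} P_c P_a \neq 0$, because $c$ overwrites it.

\section{A non-vanishing estimate}

We will replace each $P_x$ by a nearby operator, and we will need a lower bound for arbitrarily long products. Over a non-archimedean field the ultrametric inequality is enough for this. The following statement treats all fields at once. It is a crude form of the zero-freeness criteria of Shearer and Dobrushin, for which see \cite{SS}. We include the standard induction.

\begin{polymer}
Let $X$ be a finite graph in which every vertex has at most $b$ neighbours, where $b \geq 1$, and let $\delta = (3 b^2 2^{b+1})^{-1}$. Let $w$ be a $K$-valued function on the sets of vertices of $X$ with the following properties.
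\begin{enumerate}
\item $w(\emptyset) = 1$, and $|w(I)| \leq \delta^{|I|}$ for every $I$.
\item $w(I \cup I') = w(I)w(I')$ whenever $I$ and $I'$ are disjoint and no edge joins them.
\end{enumerate}
If $X$ has $n$ vertices, then $\left| \sum_I w(I) \right| \geq 2^{-n}$.
\end{polymer}

\paragraph{Proof.} For a set of vertices $J$, let $Z(J) = \sum_{I \subset J} w(I)$. We show by induction on $|J|$ that
$$|Z(J)| \geq \tfrac{1}{2} |Z(J \setminus \{i\})| \qquad \text{for every } i \in J.$$
Since $Z(\emptyset) = 1$, this implies the proposition.

For a set of vertices $C$, let $\overline{C}$ consist of $C$ and its neighbours. Sort the subsets of $J$ that contain $i$ according to the connected component $C$ of $i$ in the subgraph they span. This gives
$$Z(J) = Z(J \setminus \{i\}) + \sum_{C} w(C)\, Z(J \setminus \overline{C}),$$
where $C$ runs over the connected subsets of $J$ that contain $i$. The set $J \setminus \overline{C}$ is obtained from $J \setminus \{i\}$ by removing at most $(b+1)|C|$ vertices. By the induction hypothesis,
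$$|Z(J \setminus \overline{C})| \leq 2^{(b+1)|C|}\, |Z(J \setminus \{i\})|.$$
A connected set of $l$ vertices that contains $i$ is traced out by a walk of length $2l-2$ starting at $i$, so there are at most $b^{2l}$ such sets. The sum over $C$ is therefore bounded in absolute value by
$$|Z(J \setminus \{i\})| \sum_{l \geq 1} (b^2 2^{b+1} \delta)^l = \tfrac{1}{2} |Z(J \setminus \{i\})|,$$
which completes the induction. $\Box$

\section{Arithmetic lattices}

Throughout this section $\Lambda$ is a lattice in $\bG(K)$ and $\rank_K \bG > 8$. This is the case in Theorem 1, since $M \geq 2$.

\paragraph{Arithmeticity.} By Margulis' arithmeticity theorem \cite[Chapter IX]{Margulis}, there are a number field $F$, a place $v$ of $F$ with $F_v = K$, a simply connected absolutely almost simple $F$-group $\bH$, and a $K$-isogeny $\pi : \bH \to \bG$ with the following properties.
\begin{enumerate}
\item The group $\bH(F_u)$ is compact for every archimedean place $u \neq v$. In particular these places are real.
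\item Let $\cO$ be the ring of elements of $F$ that are integral at all finite places other than $v$. Then $\pi(\bH(\cO))$ is commensurable with $\Lambda$.
\end{enumerate}

We use two more standard facts \cite[Section I.3]{Margulis}. First, an $F$-homomorphism $\bL \to \bH$ maps a finite index subgroup of $\bL(\cO)$ into $\bH(\cO)$. Second, if $\bL$ is a semisimple $F$-group and $\bL(F_u)$ is compact for every archimedean $u \neq v$, then $\bL(\cO)$ is a lattice in $\bL(K)$.

\paragraph{The degree of a lattice.} Because of the assumption on the rank, $\bH$ is of classical type and is not of type $D_4$. By the classification of such groups \cite[Section 2.3]{PR}, one of the following holds.
\begin{enumerate}
\item $\bH = SL_m(D)$, for a central division algebra $D$ over $F$.
\item $\bH$ is the simply connected cover of the special unitary group of a nondegenerate hermitian or skew-hermitian form $h$ on $D^m$. Here $D$ is a division algebra with an involution, and $F$ is the field of central elements fixed by the involution.
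\end{enumerate}
The second case includes symmetric and alternating forms over $D = F$.

\paragraph{Definition} The \textit{degree} $d = d(\Lambda)$ of $\Lambda$ is the degree of $D$ over its center.

\bigskip

If $\bG$ is not of type $A$, then $D$ is either $F$ or a quaternion algebra, so $d \leq 2$. In all cases the absolute rank of $\bH$ is at most $md$, and so
\begin{equation} \label{mbound}
m \geq \frac{\rank_K \bG}{d}.
\end{equation}

\paragraph{Isotropic subspaces.} Let $f$ be a nondegenerate hermitian or skew-hermitian form on $D^l$, with $l \geq 5$. For a place $u$ of $F$, put $D_u = D \otimes_F F_u$, and let $i_u(f)$ be the largest rank of a free totally isotropic $D_u$-submodule of $D_u^l$. There are two possibilities (see \cite[Section 2.3]{PR} and \cite[Chapter 10]{Scharlau}).

\begin{itemize}
\item[(a)] The center of $D_u$ is $F_u \times F_u$. Then $i_u(f) = \lfloor l/2 \rfloor$, and the special unitary group of $f$ is not compact at $u$.
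\item[(b)] $D_u$ is an algebra of $s \times s$ matrices over a division algebra $B$, where $s \leq d$. Morita equivalence, which respects orthogonal sums and multiplication by elements of $F_u$, turns $f$ into a form of dimension $ls$ over $B$. Let $j$ be the Witt index of this form. Then $i_u(f) = \lfloor j/s \rfloor$, and $j$ is the $F_u$-rank of the special unitary group of $f$. If $u$ is finite, then $j \geq (ls-4)/2$. If $u$ is archimedean and $j=0$, then the form over $B$ is a multiple of a definite hermitian form over $\mathbb{R}$, $\mathbb{C}$ or $\mathbb{H}$.
\end{itemize}
In particular,
\begin{equation} \label{finiteplaces}
i_u(f) \geq \left\lfloor \frac{l-4}{2} \right\rfloor \quad \text{for every finite place } u.
\end{equation}

A theorem of Harder \cite{Harder} (see also \cite{Borovoi}) states that a projective variety over a number field, homogeneous under a connected linear algebraic group, has a rational point if it has a point over every completion. When $2\kappa < l$, this applies to the variety of totally isotropic subspaces of $D^l$ of dimension $\kappa$, and gives:
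\begin{itemize}
\item[(H)] If $2\kappa < l$ and $i_u(f) \geq \kappa$ for every place $u$, then $f$ has a totally isotropic $D$-subspace of dimension $\kappa$.
\end{itemize}

\paragraph{Example.} Let $\ell$ be an odd prime, and let $E$ be an imaginary quadratic field in which $p$ splits. Choose another split prime, and let $D$ be the central division algebra over $E$ that has invariants $1/\ell$ and $-1/\ell$ at the two places above this prime and is split elsewhere. The algebra $D$ has degree $\ell$ and carries a positive involution of the second kind. The special unitary group of this involution is compact over $\mathbb{R}$ and is isomorphic to $SL_\ell$ over $\mathbb{Q}_p$. Its $\mathbb{Z}[1/p]$-points thus form a lattice $\Lambda$ in $SL_\ell(\mathbb{Q}_p)$, with $d(\Lambda) = \ell$.

An element of $\Lambda$ that is central in $D$ is an $\ell$-th root of unity. Since $\ell$ is prime, any other element generates a maximal subfield of $D$, and so has an abelian centralizer. Hence $\Lambda$ does not contain the right-angled Artin group $F_2 \times \mathbb{Z}$. This shows that the dependence on $d(\Lambda)$ in Theorem 1 cannot be removed.

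\section{Proof of Theorem 1}

\subsection{The embedding criterion}

\begin{criterion}
There is a number $\epsilon > 0$, depending only on $\cR$, with the following property. For each vertex $a$ let $g_a \in GL(V_a)$, and put $g_{a^{-1}} = g_a^{-1}$. Suppose that for every letter $x$ there is a scalar $t_x \in K$ such that
$$|t_x| \geq 4 \qquad \text{and} \qquad \| t_x^{-1} g_x - P_x \| \leq \epsilon.$$
Then the homomorphism $\rho : A_\Gamma \to GL(V)$ defined by the elements $g_a$ satisfies
$$\|\rho(\gamma)\| \geq \frac{2^{|\gamma|}}{M} \qquad \text{for every } \gamma \in A_\Gamma.$$
\end{criterion}

\paragraph{Proof.} Let $\nu = |\cR|$ and $b = \nu^2 + 2\nu$. Let $\delta$ be as in Proposition 3.1, and set $\epsilon = \delta / M$. Write $g_x = t_x(P_x + R_x)$, so that $R_x$ is an operator on $V_a$ with $\|R_x\| \leq \epsilon$.

Let $x_n \cdots x_1$ be a geodesic word representing $\gamma$, and let $\sigma_0$ be the state given by Lemma 2.1. Let $\omega$ be the linear form on $V$ that takes the value $1$ on every state. Expanding the product, we get
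\begin{equation} \label{expansion}
\omega(\rho(\gamma)\sigma_0) = t_{x_1} \cdots t_{x_n} \sum_{I \subset \{1, \ldots, n\}} w(I), \qquad w(I) = \omega(Q_n \cdots Q_1 \sigma_0),
\end{equation}
where $Q_i = R_{x_i}$ for $i \in I$ and $Q_i = P_{x_i}$ for $i \notin I$. We will check that $w$ satisfies the hypotheses of Proposition 3.1.

Say that $j$ is the \textit{predecessor of $i$ along} a register $e$ if $a_i \in e$ and $j$ is the largest index less than $i$ with $a_j \in e$. An index has at most $\nu$ predecessors, and is a predecessor of at most $\nu$ indices. Let $X$ be the graph on $\{1, \ldots, n\}$ in which two distinct indices are joined if one is a predecessor of the other, or if both are predecessors of a common index. Every vertex of $X$ has at most $b$ neighbours.

Consider a sequence of local states $\xi_i \in \Sigma_{a_i}$, for $1 \leq i \leq n$. We think of $\xi_i$ as the output of the $i$-th operator. The corresponding input $\eta_i \in \Sigma_{a_i}$ is given by $\eta_i(e) = \xi_j(e)$ if $j$ is the predecessor of $i$ along $e$, and by $\eta_i(e) = \sigma_0(e)$ if $i$ has no predecessor along $e$. Since $Q_i$ does not change the registers that do not contain $a_i$, matrix multiplication gives
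$$w(I) = \sum_{\xi_1, \ldots, \xi_n} \ \prod_{i=1}^n Q_i(\xi_i, \eta_i),$$
where $Q_i(\xi, \eta)$ is the coefficient of $\xi$ in $Q_i \eta$.

If $i \notin I$, then only $\xi_i = [x_i]$ contributes to this sum, and the $i$-th factor is then $0$ if $\eta_i = [x_i^{-1}]$ and $1$ otherwise. If in addition $i$ has no predecessor in $I$, then $\eta_i$ is the input that occurs in the product $P_{x_n} \cdots P_{x_1}\sigma_0$, and the factor is $1$ by Lemma 2.1. Let $\partial I$ be the set of indices outside $I$ that have a predecessor in $I$. We have shown that
\begin{equation} \label{localformula}
w(I) = \sum_{(\xi_i)_{i \in I}} \ \prod_{i \in I} R_{x_i}(\xi_i, \eta_i) \prod_{i \in \partial I} P_{x_i}([x_i], \eta_i),
\end{equation}
where the inputs are computed with $\xi_j = [x_j]$ for $j \notin I$.

The sum (\ref{localformula}) has at most $M^{|I|}$ terms, each of absolute value at most $\epsilon^{|I|}$. Thus $w(\emptyset) = 1$ and $|w(I)| \leq \delta^{|I|}$. Now suppose that $I$ and $I'$ are disjoint and that no edge of $X$ joins them. By the definition of $X$, the sets $I \cup \partial I$ and $I' \cup \partial I'$ are disjoint. Moreover no index in $I \cup \partial I$ has a predecessor in $I'$, and no index in $I' \cup \partial I'$ has a predecessor in $I$. So the sum (\ref{localformula}) for $I \cup I'$ is the product of the sums for $I$ and for $I'$, that is, $w(I \cup I') = w(I)w(I')$.

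Proposition 3.1 and (\ref{expansion}) now give $|\omega(\rho(\gamma)\sigma_0)| \geq 4^n 2^{-n} = 2^n$. The left hand side is the absolute value of a sum of $M$ entries of $\rho(\gamma)$, and the result follows. $\Box$

\subsection{The unitary subgroup}

We now place the tensor product $V$ inside the arithmetic group. Keep the notation of Section 4, and let $r = \rank_K \bG$. Since $d \leq 2$ outside type $A$, both hypotheses of Theorem 1 imply that
$$r \geq 8dM.$$
By (\ref{mbound}), we then have $m \geq 8M$.

By weak approximation, there is an element $\theta \in F$ that is not a square in $F$, is a square in $F_v = K$, and is negative at every archimedean place $u \neq v$. Let $E = F(\sqrt{\theta})$. Equip $E^\Sigma$ with the hermitian form $\sum_\sigma \overline{z}_\sigma z_\sigma$, and let $\bL$ be its special unitary group. This is a simply connected semisimple $F$-group. Define $\bL_a$ in the same way, using $E^{\Sigma_a}$.

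The hermitian space $E^{\Sigma_a}$ is a tensor factor of $E^\Sigma$, so $\bL_a$ is an $F$-subgroup of $\bL$. Since $\theta$ is a square in $K$, there is an embedding $E \to K$ over $F$, and it induces compatible identifications
$$\bL(K) = SL(V), \qquad \bL_a(K) = SL(V_a).$$
At the archimedean places $u \neq v$, the groups $\bL$ and $\bL_a$ are compact.

\begin{unitary}
There is an $F$-homomorphism $\bL \to \bH$ with finite kernel.
\end{unitary}

\paragraph{Proof.} Regard $\sum_\sigma \overline{z}_\sigma z_\sigma$ as a quadratic form $q$ over $F$. It has dimension $2M$, it is positive definite at every archimedean $u \neq v$, and $\bL \subset SO(q)$. If $\bH = SL_m(D)$, then the inclusions $SO(q) \subset SL_{2M} \subset SL_m \subset \bH$ prove the proposition.

Suppose that $\bH$ is associated with a form $h$ on $D^m$. Let $h_1$ be the restriction of $h$ to a nonzero nondegenerate subspace of least dimension. This dimension is $2$ if $h$ is an alternating form over $F$, and is $1$ otherwise. Let $h_0 = q \otimes h_1$, a form of the same kind as $h$, and let $\kappa \leq 4M$ be its dimension. Note that $m \geq \kappa + 4$.

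We claim that $h_0$ is an orthogonal summand of $h$. Let $f = h \perp (-h_0)$, which has dimension $m + \kappa > 2\kappa$. We check that $i_u(f) \geq \kappa$ at every place $u$.

If $u$ is finite, this follows from (\ref{finiteplaces}) and the inequality $m \geq \kappa + 4$.

If $u = v$, then $i_v(f) \geq i_v(h)$. In case (a) of Section 4 we have $i_v(h) = \lfloor m/2 \rfloor \geq 4M$. In case (b) we have $i_v(h) = \lfloor r/s \rfloor \geq \lfloor r/d \rfloor \geq 8M$.

If $u \neq v$ is archimedean, then $\bH(F_u)$ is compact. So we are in case (b), and $h$ corresponds to a definite form. The form corresponding to $h_1$ is definite of the same sign. Since $q$ is positive definite at $u$, the same is true for $h_0$. Definite forms of a given sign are classified by their dimension, so $h_0$ is an orthogonal summand of $h$ over $D_u$. The diagonal in $h_0 \perp (-h_0)$ then shows that $i_u(f) \geq \kappa$.

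By (H), the form $f$ has a totally isotropic subspace of dimension $\kappa$. It therefore has a hyperbolic summand of dimension $2\kappa$, so that $f \cong h' \perp h_0 \perp (-h_0)$ for some $h'$. Witt cancellation gives $h \cong h' \perp h_0$, as claimed.

The group $SO(q)$ acts faithfully by isometries on $h_0 = q \otimes h_1$, and hence on $h$. Since $\bL$ is connected and semisimple, its image lies in the special unitary group of $h$. Since $\bL$ is simply connected, this embedding lifts to an $F$-homomorphism $\bL \to \bH$. $\Box$

\subsection{Choosing the generators}

It remains to find lattice elements to which Proposition 5.1 applies. Because the commutation relations hold automatically, we can choose them one vertex at a time.

\begin{recurrence}
Let $a$ be a vertex of $\Gamma$, let $\Delta$ be a lattice in $SL(V_a)$, and let $\epsilon > 0$. There are $g \in \Delta$ and $t \in K$ with $|t| \geq 4$ such that
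$$\|t^{-1} g - P_a\| \leq \epsilon \qquad \text{and} \qquad \|t^{-1} g^{-1} - P_{a^{-1}}\| \leq \epsilon.$$
\end{recurrence}

\paragraph{Proof.} Choose $\lambda \in K$ with $|\lambda| > 1$, and let
$$z = \lambda P_a + \lambda^{-1} P_{a^{-1}} + (1 - P_a - P_{a^{-1}}).$$
The operators $P_a$ and $P_{a^{-1}}$ are idempotents of rank one, and their products in both orders vanish. Hence $z \in SL(V_a)$, and as $j \to \infty$ we have
$$\lambda^{-j} z^j \to P_a, \qquad \lambda^{-j} z^{-j} \to P_{a^{-1}}.$$
By continuity, there are an open neighbourhood $U$ of the identity in $SL(V_a)$ and an integer $j_0$ such that, for $j \geq j_0$, every $g \in U z^j U^{-1}$ satisfies the required inequalities with $t = \lambda^j$.

Right translation by $z$ preserves a finite measure on $\Delta \backslash SL(V_a)$, and the image of $U$ has positive measure. By Poincar\'e recurrence, there are arbitrarily large $j$ for which $\Delta U z^j$ meets $\Delta U$. For such $j$ the set $U z^j U^{-1}$ contains an element of $\Delta$. $\Box$

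\paragraph{Proof of Theorem 1.} Let $\psi : \bL \to \bG$ be the $K$-homomorphism obtained by composing the map of Proposition 5.2 with $\pi$. It has finite kernel. By the facts recalled in Section 4, the group
$$\Delta = \{ g \in \bL(\cO) : \psi(g) \in \Lambda \}$$
has finite index in $\bL(\cO)$. For each vertex $a$, the group $\Delta \cap \bL_a(F)$ is thus commensurable with $\bL_a(\cO)$, and so it is a lattice in $\bL_a(K) = SL(V_a)$.

Let $\epsilon$ be the constant of Proposition 5.1, and use Lemma 5.3 to choose an element $g_a$ in each of these lattices. We obtain a homomorphism $\rho : A_\Gamma \to \Delta$ with $\|\rho(\gamma)\| \geq 2^{|\gamma|}/M$.

The map $\psi : SL(V) \to \bG \subset SL_N$ is a finite morphism, so the entries of $g$ are integral over the $K$-algebra generated by the entries of $\psi(g)$. Hence there is a constant $C$ such that $\|g\| \leq C(1 + \|\psi(g)\|)^C$ for all $g \in SL(V)$. It follows that $\log \|\psi(\rho(\gamma))\|$ grows at least linearly in $|\gamma|$. In particular the kernel of $\psi \circ \rho$ is finite, and it is trivial because $A_\Gamma$ is torsion free. The image of $\psi \circ \rho$ is the required subgroup of $\Lambda$. $\Box$

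\paragraph{Proof of Corollary 2.} A finite index subgroup of $H$ is quasi-isometrically embedded in some $A_\Gamma$ \cite{HW}, so we can take $r(H) = 16 M(\Gamma)$. For every $n \geq 2$ there are closed hyperbolic $n$-manifolds whose fundamental groups are virtually compact special, namely the arithmetic manifolds defined by quadratic forms \cite{BHW, Agol}. A finite index subgroup of such a group is the fundamental group of a finite cover. $\Box$

\paragraph{Proof of Corollary 3.} Let $H_0 < H$ be a subgroup of finite index $j$ that embeds in $A_\Gamma$, and let $n = 16M(\Gamma) + 4$. Let $\bG$ be the special orthogonal group of the sum of $n$ squares. Over $\mathbb{Q}_p$ this form has Witt index at least $(n-4)/2 = 8M(\Gamma)$. Since $\bG(\mathbb{R})$ is compact, $SO_n(\mathbb{Z}[1/p])$ is a cocompact lattice in $\bG(\mathbb{Q}_p)$, and its degree is $1$.

The proof of Theorem 1 used only the inequality $r \geq 8dM$, so $H_0$ embeds in $SO_n(\mathbb{Z}[1/p])$. The induced representation embeds $H$ in $O_{nj}(\mathbb{Z}[1/p])$. Its direct sum with its determinant embeds $H$ in $SO_N(\mathbb{Z}[1/p])$, where $N = nj+1$ does not depend on $p$. Closed hyperbolic $3$-manifold groups satisfy the hypothesis by \cite{Agol}. $\Box$

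\end{document}
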